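\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{section}{part}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{mainlemma}{Main Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\BB}{\mathbf{B}}

\begin{document}

\title{The Sharp Finiteness Constant for Smooth Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The finiteness principle of Fefferman, Israel and Luli \cite{FIL} reduces a smooth selection problem to the same problem on sets of at most $k^\#$ points. In this paper we determine the smallest $k^\#$ for which this reduction is valid. For scalar interpolation, our answer is the one conjectured by Shvartsman \cite{S08}.

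Throughout, $m,n,D$ are positive integers. The space $C^m(\R^n,\R^D)$ carries the norm $\max_{|\alpha|\le m}\sup|\partial^\alpha F|$. A \underline{modulus} is a nondecreasing function $\omega:(0,1]\to(0,1]$ such that $\omega(0+)=0$, $\omega(1)=1$, and $\omega(t)/t$ is nonincreasing. The space $C^{m-1,\omega}(\R^n,\R^D)$ consists of the $C^{m-1}$ functions for which the norm
\[
\max\Big\{\max_{|\alpha|\le m-1}\sup|\partial^\alpha F|,\ \max_{|\alpha|=m-1}\ \sup_{0<|z-w|\le1}\frac{|\partial^\alpha F(z)-\partial^\alpha F(w)|}{\omega(|z-w|)}\Big\}
\]
is finite. For $\omega(t)=t$ this is $C^{m-1,1}(\R^n,\R^D)$. We omit $\R^D$ from the notation when $D=1$. Given sets $K(z)\subset\R^D$, a \underline{selection on $S$} is a function $F:\R^n\to\R^D$ with $F(z)\in K(z)$ for all $z\in S$.

Our starting point is the following result \cite[Theorem 3]{FIL}.

\begin{theorem}[Fefferman--Israel--Luli]\label{T1}
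There are constants $k^\#$, $C^\#$, depending only on $m,n,D$, with the following properties.
\begin{description}
\item[(A) $C^m$ FLAVOR] Let $E\subset\R^n$ be finite, and let $K(z)\subset\R^D$ be convex for $z\in E$. If every $S\subset E$ with $\#(S)\le k^\#$ has a selection of $C^m$ norm at most $1$, then $E$ has a selection of $C^m$ norm at most $C^\#$.
\item[(B) $C^{m-1,1}$ FLAVOR] Let $E\subset\R^n$ be arbitrary, and let $K(z)\subset\R^D$ be closed and convex for $z\in E$. If every $S\subset E$ with $\#(S)\le k^\#$ has a selection of $C^{m-1,1}$ norm at most $1$, then $E$ has a selection of $C^{m-1,1}$ norm at most $C^\#$.
\end{description}
\end{theorem}

When $D=1$ and each $K(z)$ is a point, this is Fefferman's finiteness principle for interpolation \cite{F05}, which had been conjectured by Brudnyi and Shvartsman \cite{BS94}. The proofs in \cite{F05,FIL} give very large values of $k^\#$. Bierstone and Milman \cite{BM} and Shvartsman \cite{S08} lowered $k^\#$ to $2^{\dim\mathcal P}$ for interpolation, where $\mathcal P$ is the space of polynomials of degree at most $m-1$ on $\R^n$. Jiang, Luli and O'Neill \cite{JLO} then proved Theorem \ref{T1} with
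\[
k^\#=2^{D\dim\mathcal P}.
\]
To our knowledge, this is the best general bound so far.

The optimal constant for interpolation is $m+1$ when $n=1$, by Whitney's method \cite{W2}. It is $3\cdot2^{n-1}$ when $m=2$; see Shvartsman \cite{S87} and Brudnyi--Shvartsman \cite{BS01}. For $m=1$, Fefferman and Shvartsman \cite{FS} proved a selection theorem on all metric spaces with the sharp constant $2^D$. Shvartsman \cite{S08} (see also \cite{S18}) conjectured that the optimal constant for interpolation is always
\begin{equation}\label{N}
N=N(m,n)=\prod_{\substack{\beta\in\mathbb Z_{\ge0}^{n-1}\\|\beta|\le m-1}}(m+1-|\beta|)
=\prod_{i=0}^{m-1}(m+1-i)^{\binom{n+i-2}{i}}.
\end{equation}
(For $n=1$, the only multiindex $\beta$ is the empty one, and $N=m+1$.)

Our main result is as follows.

\begin{theorem}\label{T2}
Both flavors of Theorem \ref{T1} hold with
\[
k^\#=N(m,n)^D
\]
and a constant $C^\#$ depending only on $m,n,D$. Neither flavor holds with a smaller $k^\#$, whatever the value of $C^\#$.
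\end{theorem}

For example, $N(m,2)=(m+1)!$, whereas $2^{\dim\mathcal P}=2^{m(m+1)/2}$ in the plane. Also $N(3,3)=288$, against $1024$. For curves in $\R^D$ the optimal constant is $(m+1)^D$.

We also prove Shvartsman's conjecture for each modulus separately.

\begin{theorem}\label{T3}
Let $\omega$ be a modulus, $E\subset\R^n$ arbitrary, and $f:E\to\R$. Suppose that on every subset of $E$ with at most $N(m,n)$ points, $f$ agrees with a function of $C^{m-1,\omega}$ norm at most $1$. Then $f$ extends to a function of $C^{m-1,\omega}$ norm at most $C(m,n)$. There is no modulus $\omega$ for which $N(m,n)$ can be lowered, even if the constant is allowed to depend on $\omega$.
\end{theorem}

The same number governs interpolation by nonnegative functions. This sharpens \cite[Theorem 4]{FIL}.

\begin{theorem}\label{T4}
Let $f:E\to[0,\infty)$, in either of the following settings.
\begin{description}
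\item[(A) $C^m$ FLAVOR] $E\subset\R^n$ is finite, and norms are taken in $C^m(\R^n)$.
\item[(B) $C^{m-1,1}$ FLAVOR] $E\subset\R^n$ is arbitrary, and norms are taken in $C^{m-1,1}(\R^n)$.
\end{description}
Suppose that on every subset of $E$ with at most $N(m,n)$ points, $f$ agrees with a nonnegative function on $\R^n$ of norm at most $1$. Then $f$ extends to a nonnegative function of norm at most $C(m,n)$. In neither flavor can $N(m,n)$ be lowered.
\end{theorem}

These results rest on two statements about finite sets. In both, $\X$ is either $C^m(\R^n,\R^D)$ or $C^{m-1,\omega}(\R^n,\R^D)$ for a modulus $\omega$.

\begin{theorem}\label{T5}
Let $E\subset\R^n$ have $k>N^D$ points, and let $K(z)\subset\R^D$ be convex for $z\in E$. If every proper subset of $E$ has a selection of $\X$ norm at most $1$, then $E$ has a selection of $\X$ norm at most $C(m,n,D,k)$.
\end{theorem}

\begin{theorem}\label{T6}
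Given $\X$ and $M>0$, there are a set $E\subset\R^n$ with $N^D$ points and affine hyperplanes $K(z)\subset\R^D$, $z\in E$, such that every proper subset of $E$ has a selection of $\X$ norm at most $1$, but $E$ has no selection of $\X$ norm at most $M$.
\end{theorem}

The plan of improving $k^\#$ by means of a result for sets of bounded size comes from \cite{BM,S08}. The use of a tree of clusters and of duality follows \cite{BM,JLO}. What is new is the way we count the points, which we now outline.

A sequence of counterexamples to Theorem \ref{T5} gives a single configuration over a field with infinitesimals. There, $E$ is organized exactly into a tree of clusters, and unit balls become lattices. Choose coordinates $(x,y)\in\R\times\R^{n-1}$ with $x$ generic. The $\R^D$-valued polynomials of degree at most $m-1$ then have a basis made of \underline{chains}
\[
y^\beta\ee_l,\ \ xy^\beta\ee_l,\ \ \dots,\ \ x^{m-1-|\beta|}y^\beta\ee_l ,
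\]
where $\ee_1,\dots,\ee_D$ is the standard basis of $\R^D$. Give a chain of length $\kappa$ the weight $\kappa+1$, and give a family of chains the product of their weights. The above basis has weight $N^D$.

We attach to each cluster a module over $\R[X]$, and let $\Phi$ be the least weight of a family of chains that spans it. The Main Lemma says that a cluster has at most $\Phi$ points. It is proved by showing that the values of $\Phi$ for the children of a cluster add up to at most the value for the cluster itself. To obtain this inequality, we do not give the children their natural unit balls. We give them instead the largest sublattice of the parent's lattice that is stable under multiplication by $x$, rescaled to the diameter of the parent.

The examples of Theorem \ref{T6} are nested clusters, in the spirit of Shvartsman's examples for $m=2$ \cite{S87,BS01}. Each chain contributes one level of nesting.

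Our argument uses compactness, so it gives no explicit value of $C^\#$. We make no claim about the optimal constant for the general shape fields of \cite{FIL}, for which the bound of \cite{JLO} remains available. For the size of the multiplicative constant in the interpolation problem, see \cite{CFI,FK}. The subject as a whole originates in the work of Whitney \cite{W1,W2} and Glaeser \cite{G}.

\part{Chains and Lattices}

\section{Notation and Preliminaries}\label{prelim}

We write $\|\cdot\|$ for the norm of $\X$, and we put $\omega(t)=t$ when $\X=C^m$. Always $t\le\omega(t)$. The Taylor polynomial of $F$ at $z$ of degree $m-1$ is denoted by $J_zF$. The following standard facts hold with $C$ depending only on $m,n,D$. First, for $0<|z-w|\le1$ and $|\alpha|\le m-1$,
\begin{equation}\label{taylor}
|\partial^\alpha(J_zF-J_wF)(z)|\le C\|F\|\,|z-w|^{m-1-|\alpha|}\omega(|z-w|).
\end{equation}
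Second, $\omega(r)\min(1,t/r)\le\omega(t)$ for $r,t\in(0,1]$. Hence, for $F\in C^m$,
\begin{equation}\label{bump}
|\partial^\alpha F|\le r^{m-1-|\alpha|}\omega(r)\ \text{ for all }|\alpha|\le m\quad\Longrightarrow\quad\|F\|\le C.
\end{equation}
Third, $\|\phi F\|\le C\|\phi\|_{C^m}\|F\|$ for scalar functions $\phi$.

We fix $\chi\in C_0^\infty(\R^n)$ with $0\le\chi\le1$, equal to $1$ near the origin and supported in $\{|z|\le1/2\}$. We write $\one_V$ for the indicator function of a set $V$, and $\one_z$ for that of a point $z$.

Let $R$ be the ultrapower of $\R$ along a nonprincipal ultrafilter on $\mathbb N$. Thus $R$ is an ordered field, whose elements are real sequences identified when they agree on a set in the ultrafilter. Let $O\subset R$ be the ring of elements bounded by a real number, and let $\oo\subset O$ be the ideal of infinitesimals. Then $O/\oo=\R$. We write $a\lesssim b$ for $a\in Ob$, and $a\ll b$ for $a\in\oo b$.

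A \underline{lattice} $\M$ in a finite-dimensional $R$-vector space is the $O$-span of a basis. The quotient $\M/\oo\M$ is a real vector space of the same dimension. The following facts are proved by Gaussian elimination, with an entry of largest absolute value as pivot.
\begin{itemize}
\item[(L1)] A finitely generated $O$-submodule that spans the vector space is a lattice.
\item[(L2)] If $\V$ is an $R$-subspace, then $\M\cap\V$ is a lattice in $\V$, and its image in $\M/\oo\M$ has dimension $\dim_R\V$.
\item[(L3)] Elements of $\M$ whose classes form a basis of $\M/\oo\M$ form an $O$-basis of $\M$.
\end{itemize}

\section{Covering by Chains}

In this section, ``module'' means $\R[X]$-module. A \underline{chain} of length $\kappa\ge0$ in a module $A$ is a list $\pi,X\pi,\dots,X^{\kappa-1}\pi$ with $\pi\in A$.

\begin{definition}
Let $\Pi$ be a finite-dimensional real subspace of a module $A$. A \underline{cover} of $\Pi$ is a finite family of chains in $A$ whose real span contains $\Pi$. If the chains have lengths $\kappa_j$, then the \underline{weight} of the cover is $\prod_j(\kappa_j+1)$. We write $\Phi(\Pi)$ for the least weight of a cover. In particular, $\Phi(\Pi)\ge1$.
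\end{definition}

We record three elementary properties.
\begin{itemize}
\item[(F1)] $\Phi$ does not increase when we pass to a subspace, or to the image under a module homomorphism. It is unchanged if $X$ is replaced by $X-c$ with $c\in\R$.
\item[(F2)] If $T\subset A$ is a finite-dimensional cyclic submodule, and $\bar\Pi$ is the image of $\Pi$ in $A/T$, then $\Phi(\Pi)\le(\dim T+1)\Phi(\bar\Pi)$.
\item[(F3)] If $A$ is finite-dimensional, then any cover of $A$ of least weight is a basis of $A$.
\end{itemize}
Property (F1) is clear. For (F2), lift a cover of $\bar\Pi$ and add one chain spanning $T$. For (F3), suppose that $\sum p_j(X)\pi_j=0$ is a nontrivial relation with $\deg p_j<\kappa_j$. Multiply it by the largest power of $X$ that preserves these inequalities. The new relation involves the last element of some chain, so that chain can be shortened.

Put $a_i=\log\frac{(i+1)^2}{i(i+2)}>0$ for $i\ge1$. Since $\sum_{i\ge k}a_i=\log\frac{k+1}{k}$, we have
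\begin{equation}\label{log}
\log(\kappa+1)=\sum_{i\ge1}a_i\min(i,\kappa)\qquad(\kappa=0,1,2,\dots).
\end{equation}

The next lemma uses the classical normal form of Kronecker and Brunovsk\'y \cite{Br}. We include the short argument.

\begin{lemma}\label{flag}
Let $\Pi_0\supset\Pi_1\supset\cdots$ be finite-dimensional subspaces of a module, with $X\Pi_{i+1}\subset\Pi_i$ for $i\ge0$. Assume that $\Pi_1$ contains no nonzero submodule. Then
\[
\log\Phi(\Pi_0)\le\sum_{i\ge1}a_i(\dim\Pi_0-\dim\Pi_i).
\]
\end{lemma}

\begin{proof}
For $i=1,2,\dots$ in turn, replace $\Pi_{i+1}$ by $\{\pi\in\Pi_1:X\pi\in\Pi_i\}$. This preserves the hypotheses and can only decrease the right-hand side. The sequence $\Pi_i$ stabilizes at a submodule contained in $\Pi_1$, so it is eventually zero. Moreover, $X$ now induces injections $\Pi_{i+1}/\Pi_{i+2}\to\Pi_i/\Pi_{i+1}$ for all $i\ge0$.

Choose bases of these quotients in order of decreasing $i$, each extending the image of the previous one. We obtain a basis of $\Pi_0$ made of chains, and exactly $\dim(\Pi_i/\Pi_{i+1})$ of their lengths $\kappa_j$ exceed $i$. Hence $\dim\Pi_0-\dim\Pi_i=\sum_j\min(i,\kappa_j)$. Now apply \eqref{log}.
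\end{proof}

The following inequality is the source of the formula \eqref{N}. It is in the spirit of Rosenbrock's comparison of controllability indices with invariant factors \cite{Ro}.

\begin{lemma}[Splitting Lemma]\label{split}
Let $f':A\to A'$ and $f'':A\to A''$ be module homomorphisms, where $A'$ and $A''$ are finite-dimensional and are annihilated by coprime polynomials. Let $\Pi\subset A$ be a finite-dimensional subspace containing a nonzero vector of $\ker f'\cap\ker f''$. Then
\[
\Phi(f'\Pi)+\Phi(f''\Pi)\le\Phi(\Pi).
\]
\end{lemma}

\begin{proof}
Take a cover of $\Pi$ of least weight, with initial vectors $\pi_1,\dots,\pi_h$ and lengths $\kappa_1,\dots,\kappa_h$. Define $f:\R[X]^h\to A$ by $f(p)=\sum p_j(X)\pi_j$, and set
\[
H_i=\{p\in\R[X]^h:\deg p_j<\kappa_j-i\text{ for all }j\},
\]
where $\deg0=-\infty$. Then $\Pi\subset f(H_0)$. By hypothesis, there is a nonzero $P\in H_0$ with $f'f(P)=0$ and $f''f(P)=0$.

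Write $P=qP^0$, where $q\in\R[X]$ and the entries of $P^0$ have no common factor. Put $g=\min_j(\kappa_j-\deg P^0_j)$. A multiple $sP^0$ belongs to $H_i$ if and only if $\deg s<g-i$. In particular,
\begin{equation}\label{degq}
\deg q\le g-1.
\end{equation}
Let $\bar H_i$ be the image of $H_i$ in $\R[X]^h/\R[X]P^0$. This module is torsion-free, so it has no nonzero finite-dimensional submodule. We have $X\bar H_{i+1}\subset\bar H_i$ and
\[
\dim\bar H_0-\dim\bar H_i=\sum_j\min(i,\kappa_j)-\min(i,g).
\]
Lemma \ref{flag} and \eqref{log} therefore give
\begin{equation}\label{Hbar}
(g+1)\,\Phi(\bar H_0)\le\Phi(\Pi).
\end{equation}

Let $T'\subset A'$ and $T''\subset A''$ be the cyclic submodules generated by $f'f(P^0)$ and $f''f(P^0)$. Their minimal polynomials are coprime, and both divide $q$. By \eqref{degq},
\[
\dim T'+\dim T''\le g-1.
\]
The map $f'f$ induces a homomorphism $\R[X]^h/\R[X]P^0\to A'/T'$, and the image of $\bar H_0$ contains the image of $f'\Pi$. By (F1) and (F2),
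\[
\Phi(f'\Pi)\le(\dim T'+1)\Phi(\bar H_0).
\]
In the same way, $\Phi(f''\Pi)\le(\dim T''+1)\Phi(\bar H_0)$. Add these two inequalities and apply \eqref{Hbar}.
\end{proof}

\part{The Main Lemma}

\section{Statement of the Main Lemma}\label{statement}

Let $E\subset R^n$ be finite and nonempty. Choose a linear form $x$ with real coefficients such that
\begin{equation}\label{generic}
|z-w|\lesssim|x(z)-x(w)|\qquad\text{for all }z,w\in E.
\end{equation}
Such a form exists. Indeed, each unit vector $(z-w)/|z-w|$ has a nonzero class in $O^n/\oo^n=\R^n$, and we only need $x$ to be nonzero on these finitely many classes.

For nonempty $V\subset E$, let $r_V$ be the diameter of $V$, fix a point $z_V\in V$, and put $x_V=x(z_V)$. We identify $R^V$ with the space of functions $E\to R$ that vanish off $V$, and we write $g|_V=\one_Vg$. The form $x$ acts on functions by multiplication.

We define \underline{clusters} recursively. The set $E$ is a cluster. If $U$ is a cluster with at least two points, then the classes of the equivalence relation $|z-w|\ll r_U$ on $U$ are clusters, called the \underline{children} of $U$. There are at least two of them.

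Suppose that each cluster $U$ comes with a finitely generated $O$-module $B_U\subset R^U$, and that $B_U=0$ when $U$ is a single point. Define
\begin{equation}\label{inner}
\B_{\{z\}}=O\one_z,\qquad \B_U=\bigoplus_{V\text{ child of }U}\big(\B_V+B_U|_V\big).
\end{equation}
Each $\B_U$ is a lattice in $R^U$ containing $O^U$ and $B_U$. We make two standing assumptions.
\begin{itemize}
\item[(H1)] $(x-x_U)\B_U\subset r_U\B_U$ for every cluster $U$.
\item[(H2)] $B_V\subset\oo\,(B_U|_V)$ whenever $V$ is a child of $U$.
\end{itemize}

\begin{mainlemma}
Let $U$ be a cluster, let $\rho\in R$ be positive with $r_U\ll\rho$, and let $\M$ be a lattice in $R^U$. Assume the following.
\begin{itemize}
\item[\rm(A1)] $(x-x_U)\M\subset\rho\M$.
\item[\rm(A2)] $\B_U\subset\M$ and $B_U\subset\oo\M$.
\item[\rm(A3)] $\sum_{z\in U}g(z)\in O$ for all $g\in\M$.
\item[\rm(A4)] $\one_z-\one_w\in\oo\M$ for all $z,w\in U$.
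\end{itemize}
Regard $Q=\M/(\oo\M+\B_U)$ as an $\R[X]$-module, with $X$ acting as multiplication by $(x-x_U)/\rho$. Then
\[
\#(U)\le\Phi(Q).
\]
\end{mainlemma}

The action of $X$ is well defined by (A1) and (H1). We prove the Main Lemma by induction on $\#(U)$. The base case $\#(U)=1$ holds because $\Phi\ge1$.

\section{Setup for the Induction Step}\label{setup}

Let $U,\rho,\M$ be as in the Main Lemma, with $\#(U)\ge2$, and assume the lemma for smaller clusters. Let $V_1,\dots,V_K$ be the children of $U$. Put
\[
t=(x-x_U)/r_U\in O^U.
\]
Modulo $\oo$, the function $t$ is equal to a real constant $c_k$ on $V_k$. By \eqref{generic}, these constants are distinct. Define
\[
\M'=\{g\in R^U:t^ag\in\M\text{ for all }a\ge0\}.
\]
Since $\prod_{z\in U}(t-t(z))=0$, it suffices to test $a<\#(U)$. Apply (L2) to the lattice $\M^{\#(U)}$ and the range of the injective map $g\mapsto(t^ag)_{a<\#(U)}$. We find that $\M'$ is a lattice, and that
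\begin{equation}\label{small}
\oo\M'=\{g\in R^U:t^ag\in\oo\M\text{ for all }a\ge0\}.
\end{equation}
Clearly $t\M'\subset\M'$. By (H1) and (A2),
\begin{equation}\label{sandwich}
\B_U\subset\M'\subset\M.
\end{equation}

The function $u=\prod_{w\in U\setminus V_k}(t-t(w))$ vanishes off $V_k$, and its values on $V_k$ are units of $O$. Hence
\[
\one_{V_k}=1-\prod_{z\in V_k}\big(1-u/u(z)\big)
\]
is a polynomial in $t$ with coefficients in $O$. Consequently
\[
\M'=\M_1\oplus\dots\oplus\M_K,
\]
where $\M_k=\M'|_{V_k}$ is a lattice in $R^{V_k}$.

\begin{lemma}\label{children}
For each $k$, the hypotheses of the Main Lemma hold with $V_k,r_U,\M_k$ in place of $U,\rho,\M$.
\end{lemma}

\begin{proof}
We have $r_{V_k}\ll r_U$. The function $(x-x_{V_k})/r_U$ differs from $t$ by a constant in $O$, which gives (A1). By \eqref{inner} and \eqref{sandwich}, $\M_k$ contains $\B_{V_k}$ and $B_U|_{V_k}$. Together with (H2), this gives (A2). Property (A3) is inherited from $\M$.

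Finally, let $z,w\in V_k$. Then $t(z)-t(w)\in\oo$ and $\one_w\in\M$, so for every $a\ge0$,
\[
t^a(\one_z-\one_w)=t(z)^a(\one_z-\one_w)+\big(t(z)^a-t(w)^a\big)\one_w\in\oo\M.
\]
By \eqref{small}, $\one_z-\one_w\in\oo\M_k$. This is (A4).
\end{proof}

Put
\[
A=\M'/\oo\M',\qquad A_k=\M_k/\oo\M_k,\qquad Q_k=\M_k/(\oo\M_k+\B_{V_k}).
\]
Let $X$ act on these spaces as multiplication by $t$. Then $A=\bigoplus_kA_k$, the module $A_k$ is annihilated by a power of $X-c_k$, and $Q_k$ is a quotient of $A_k$. Lemma \ref{children}, the induction hypothesis and (F1) give
\begin{equation}\label{ih}
\#(V_k)\le\Phi(Q_k)\qquad(k=1,\dots,K).
\end{equation}
It remains to show that $\sum_k\Phi(Q_k)\le\Phi(Q)$.

\section{Changing the Scale}

We keep the notation of Section \ref{setup}. Let $\Pi$ be the image of $\M'\cap\oo\M$ in $A$. Thus $\Pi$ is the kernel of the natural map $A\to\M/\oo\M$. By \eqref{small},
\begin{equation}\label{nosub}
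\Pi\text{ contains no nonzero submodule of }A.
\end{equation}
The next lemma transfers a cover from the scale $\rho$ to the scale $r_U$.

\begin{lemma}\label{transfer}
There is a subspace $\Pi_0\subset A$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\Phi(\Pi_0)\le\Phi(Q)$.
\item[\rm(b)] $\Pi\subset\Pi_0$.
\item[\rm(c)] For each $k$, the natural map $\Pi_0\to Q_k$ is onto.
\end{itemize}
\end{lemma}

\begin{proof}
Put $s=(x-x_U)/\rho$, so that $t=(\rho/r_U)s$. By (F3), there are $g_j\in\M$ and integers $\lambda_j\ge0$ such that $\prod_j(\lambda_j+1)=\Phi(Q)$ and the classes of the functions
\begin{equation}\label{basis}
s^ag_j\qquad(0\le a<\lambda_j)
\end{equation}
form a basis of $Q$. By (L3), we can complete \eqref{basis} to an $O$-basis of $\M$ by adding elements of $\B_U$. Let $\B^0\subset\B_U$ be the $O$-span of the added elements.

For $i\ge0$, let $\V_i$ be the $R$-span of the $s^ag_j$ with $0\le a<\lambda_j-i$. Let $\Pi_i$ be the image of $\V_i\cap\M'$ in $A$. Since $t\V_{i+1}\subset\V_i$, we have $X\Pi_{i+1}\subset\Pi_i$. By (L2),
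\begin{equation}\label{dims}
\dim\Pi_0-\dim\Pi_i=\sum_j\min(i,\lambda_j).
\end{equation}

We claim that $\Pi_1\subset\Pi$. Let $g=\sum\gamma_{aj}s^ag_j\in\V_1\cap\M'$. Then
\[
tg=(\rho/r_U)\sum\gamma_{aj}s^{a+1}g_j
\]
belongs to $\M$, and the functions $s^{a+1}g_j$ that occur here belong to our $O$-basis of $\M$. Hence $\gamma_{aj}\in(r_U/\rho)O\subset\oo$, and so $g\in\oo\M$. This proves the claim. Now (a) follows from Lemma \ref{flag}, together with \eqref{nosub}, \eqref{dims} and \eqref{log}.

Expanding any $g\in\M'$ in our basis of $\M$, we obtain
\begin{equation}\label{decomp}
g=v+h,\qquad v\in\V_0,\quad h\in\B^0.
\end{equation}
By \eqref{sandwich}, $h\in\M'$, and therefore $v\in\V_0\cap\M'$. If moreover $g\in\oo\M$, then $h\in\oo\B^0\subset\oo\M'$, so $g$ and $v$ have the same class in $A$. This proves (b).

For (c), apply \eqref{decomp} to an arbitrary $g\in\M_k$. By \eqref{inner}, $h|_{V_k}\in\B_{V_k}+P|_{V_k}$ for some $P\in B_U$. By (A2) and \eqref{sandwich}, $P\in\M'\cap\oo\M$. Hence, by (b), the class of $v+P$ belongs to $\Pi_0$. Its image in $Q_k$ is the class of $g$.
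\end{proof}

\section{Completing the Induction}

Let $\iota_k\in A_k$ be the class of the function $\one_z$ with $z=z_{V_k}$. We note three facts.
\begin{itemize}
\item $\iota_k\ne0$. Indeed, by (A3), the values of any function in $\oo\M'$ have infinitesimal sum.
\item $\iota_k$ maps to zero in $Q_k$, because $\one_z\in\B_{V_k}$.
\item $\iota_k-\iota_1\in\Pi_0$, by (A4) and Lemma \ref{transfer}(b).
\end{itemize}

Let $\Pi^{(k)}$ be the image of $\Pi_0$ in the module
\[
A^{(k)}=Q_1\oplus A_2\oplus\dots\oplus A_k.
\]
By Lemma \ref{transfer}(c), $\Pi^{(1)}=Q_1$. For $k\ge2$, the space $\Pi^{(k)}$ contains the nonzero vector $\iota_k$, which is the image of $\iota_k-\iota_1$. Both projections $A^{(k)}\to A^{(k-1)}$ and $A^{(k)}\to Q_k$ kill this vector. Their targets are annihilated by coprime polynomials, since $c_1,\dots,c_k$ are distinct. The Splitting Lemma and Lemma \ref{transfer}(c) give
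\[
\Phi(\Pi^{(k-1)})+\Phi(Q_k)\le\Phi(\Pi^{(k)}).
\]
Sum over $k$, and use \eqref{ih}, (F1) and Lemma \ref{transfer}(a). We obtain
\[
\#(U)\le\sum_{k=1}^K\Phi(Q_k)\le\Phi(\Pi^{(K)})\le\Phi(\Pi_0)\le\Phi(Q).
\]
The Main Lemma is proved.\qed

\part{Applications}

\section{Sets of Bounded Size}

In this section we prove Theorem \ref{T5}. The first step takes place over the real numbers.

\begin{lemma}\label{dual}
Let $E\subset\R^n$ be finite, $\#(E)\ge2$, and let $K(z)\subset\R^D$ be convex for $z\in E$. Let $M>0$. Suppose that every proper subset of $E$ has a selection of norm at most $1$, but $E$ has none of norm at most $M$. Then there are vectors $\xi_z\in\R^D$ such that the map $T:\X\to\R^E$, $TF(z)=\xi_z\cdot F(z)$, has the following properties.
\begin{itemize}
\item[\rm(D1)] $\big|\sum_{z\in E}TF(z)\big|\le\|F\|$ for all $F\in\X$.
\item[\rm(D2)] For any $z,w\in E$, there are $F$ with $\|F\|\le1$ and $h\in[-1,1]^E$ such that
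\[
\tfrac M8(\one_z-\one_w)=TF+h.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $w\in E$, let $F^w$ be a selection on $E\setminus\{w\}$ with $\|F^w\|\le1$. Let $K'(z)\subset K(z)$ be the convex hull of the points $F^w(z)$, $w\ne z$. The convex sets $\prod_zK'(z)$ and $\{F|_E:\|F\|\le M\}$ are disjoint, and the second is a bounded symmetric neighborhood of $0$. Separating them by a hyperplane and normalizing, we obtain vectors $\xi_z$ that satisfy (D1) and
\[
\sum_{z\in E}b_z\ge M,\qquad\text{where }b_z=\min_{v\in K'(z)}\xi_z\cdot v.
\]

Let $\mathcal K=\{TF+h:\|F\|\le1,\ h\in[-1,1]^E\}$. This is a symmetric convex neighborhood of $0$ in $\R^E$. Let $\theta\in\R^E$ satisfy $|\theta\cdot g|\le1$ for all $g\in\mathcal K$. In particular $|\theta(z)|\le1$ for all $z$. Write $\theta^+$ and $\theta^-$ for the largest and smallest values of $\theta$, and pick $w$ with $\theta(w)=\theta^+$. Since $TF^w(z)\ge b_z$ for $z\ne w$, we have
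\[
\sum_z(\theta^+-\theta(z))b_z\le\sum_z(\theta^+-\theta(z))\,TF^w(z)\le2.
\]
Similarly, $\sum_z(\theta(z)-\theta^-)b_z\le2$. Adding, we find that $\theta^+-\theta^-\le4/M$.

By the bipolar theorem, $\frac M4(\one_z-\one_w)$ lies in the closure of $\mathcal K$ for all $z,w\in E$. Half of this vector then lies in $\mathcal K$, which is (D2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
Suppose the theorem fails for some $k>N^D$. Then for each $\nu\in\mathbb N$ there are a space $\X_\nu$, with modulus $\omega_\nu$, and a $k$-point problem satisfying the hypotheses of Lemma \ref{dual} with $M=8\nu$.

Label the points of each problem and pass to the field $R$. We obtain a set $E\subset R^n$ with $k$ points, vectors $\xi_z\in R^D$, and an infinite element $\nu\in R$. The function $\omega$ is evaluated on $R$ term by term. For a polynomial $P$ with coefficients in $R^D$, put $TP(z)=\xi_z\cdot P(z)$.

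We first check that $r_E\ll1$. If two points $z,w$ stayed a fixed distance apart, there would be scalar functions $\phi$ of bounded $C^m$ norm with $\phi(z)=1$ and $\phi(w)=0$. Multiply (D2) by $\phi$, sum over $E$, and apply (D1) to $\phi F$. This would show that $\nu$ is bounded, which is false.

Choose $x$ as in \eqref{generic}, and complete it to real linear coordinates $(x,y)$, with $y=(y_1,\dots,y_{n-1})$. Form the clusters of $E$. It is convenient to give $E$ a formal parent $*$, with $r_*=1$ and $z_*=z_E$. A \underline{pair} $(V,U)$ will mean a cluster $V$ together with its parent $U$.

\medskip\noindent\underline{Step 1: the modules $B_U$.}
To obtain (H2), we modify $\omega$ slightly. Let $\epsilon\in\oo$ be the largest of $\nu^{-1/(2k)}$ and the ratios $r_V/r_U$ over all pairs. Put $\omega_*=1$. For each pair with $\#(V)\ge2$, put
\[
\omega_V=\omega_U\min\{\epsilon,\ \omega(r_V)/\omega(r_U)\}.
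\]
A cluster has at most $k$ ancestors, counting $*$. The properties of a modulus therefore give
\begin{equation}\label{weights}
r_V/r_U\le\omega_V/\omega_U\le\epsilon,\qquad \epsilon^k\omega(r_V)\le\omega_V\le\omega(r_V).
\end{equation}

If $U=*$, or if $U$ is a cluster with at least two points, let $\BB_U$ be the $O$-module generated by the polynomials
\begin{equation}\label{gens}
\omega_U\,r_U^{m-1-|\alpha|}\,(\,\cdot-z_U)^\alpha\ee_l\qquad(|\alpha|\le m-1,\ 1\le l\le D).
\end{equation}
This module is unchanged if we replace $z_U$ by a point at distance $\lesssim r_U$ from it, or make a real linear change of coordinates. By \eqref{weights},
\begin{equation}\label{nest}
\BB_V\subset\epsilon\BB_U\qquad\text{for each pair with }\#(V)\ge2.
\end{equation}
For clusters with at least two points, put $B_U=(T\BB_U)|_U$. Define $\B_U$ by \eqref{inner}, and set
\[
\M=\B_E+T\BB_*=O^E+\sum_{\text{pairs }(V,U)}(T\BB_U)|_V.
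\]
By (L1), $\M$ is a lattice. We will apply the Main Lemma to $E$ and $\M$, with $\rho=1$. Properties (H2) and (A2) follow from \eqref{nest}.

\medskip\noindent\underline{Step 2: (H1) and (A1).}
We claim that for each pair $(V,U)$ and each coordinate function $\zeta$, the module $\B_V+(T\BB_U)|_V$ is stable under multiplication by $(\zeta-\zeta(z_U))/r_U$. This implies both (H1) and (A1). It suffices to consider the multiplier $\phi=(\zeta-\zeta(z_V))/r_U$, which differs from the above by a constant in $O$.

We use induction on $\#(V)$. If $V$ is a point, then $\phi=0$ on $V$. Otherwise, the claim for the children of $V$ shows that $\B_V$ is stable under $(\zeta-\zeta(z_V))/r_V$, and hence under $\phi$. Let $P$ be a generator \eqref{gens} of $\BB_U$, centered at $z_V$ instead of $z_U$. If $|\alpha|<m-1$, then $\phi P\in\BB_U$. If $|\alpha|=m-1$, then
\[
\phi P=\frac{\omega_Ur_V}{\omega_Vr_U}\cdot\frac{\zeta-\zeta(z_V)}{r_V}\cdot\omega_V(\,\cdot-z_V)^\alpha\ee_l.
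\]
The first factor is at most $1$ by \eqref{weights}. The last factor belongs to $\BB_V$, and $(T\BB_V)|_V\subset\B_V$. Hence $(\phi\,TP)|_V\in\B_V$, and the claim follows.

\medskip\noindent\underline{Step 3: (A3).}
It suffices to consider $g=(TP)|_V$, where $(V,U)$ is a pair and $P$ is a generator of $\BB_U$ centered at $z_V$. There is a real $c\in(0,1)$ such that all points of $E\setminus V$ are at distance greater than $cr_U$ from $z_V$. Also $r_V\ll r_U$. Consider, term by term, the function
\[
F=\chi\big((\,\cdot-z_V)/(cr_U)\big)\,P.
\]
It equals $P$ on $V$ and vanishes on $E\setminus V$, so $TF=g$. Its norm is bounded, by \eqref{bump} and \eqref{weights}. Now (D1) gives $\sum_zg(z)\in O$.

\medskip\noindent\underline{Step 4: (A4).}
Given $z,w\in E$, take $F$ and $h$ from (D2), term by term. Then $J_{z_E}F\in\BB_*$. By \eqref{taylor} and \eqref{weights}, we have $J_{z_V}F-J_{z_U}F\in\epsilon^{-k}\BB_U$ for each pair with $V\ne E$. Telescoping along the tree gives
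\[
TF=T(J_{z_E}F)+\sum_{\text{pairs},\ V\ne E}T(J_{z_V}F-J_{z_U}F)\big|_V\in\epsilon^{-k}\M.
\]
Since $h\in O^E$ and $\epsilon^{-k}\le\nu^{1/2}$, we conclude that $\one_z-\one_w\in\nu^{-1/2}\M\subset\oo\M$.

\medskip
The Main Lemma now gives $k\le\Phi(Q)$, where $Q=\M/(\oo\M+\B_E)$. The module $Q$ is spanned by the image of $T\BB_*$. Thus it is covered by the classes of
\[
T\big((x-x_E)^a(y-y(z_E))^\beta\ee_l\big),\qquad0\le a<m-|\beta|.
\]
These form one chain of length $m-|\beta|$ for each $(\beta,l)$ with $|\beta|\le m-1$ and $1\le l\le D$. Therefore $k\le\Phi(Q)\le N^D$, a contradiction.
\end{proof}

\section{Examples}

In this section we prove Theorem \ref{T6}. The $C^m$ and $C^{m-1,1}$ norms are comparable on $C^m$ functions, and the selections that we construct on proper subsets are smooth. We may therefore assume that $\X=C^{m-1,\omega}(\R^n,\R^D)$.

Write the points of $\R^n$ as $(x,y)\in\R\times\R^{n-1}$, and let $\uu_1,\dots,\uu_{n-1}$ be the standard basis of $\R^{n-1}$. Order the monomials $y^\beta\ee_l$ with $|\beta|\le m-1$ lexicographically, according to $(l,\beta_{n-1},\dots,\beta_1)$. Call them $\pp_1,\dots,\pp_{j_*}$. For $\pp_j=y^\beta\ee_l$, put
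\[
m_j=m-|\beta|,\qquad L_jF(x)=\frac1{\beta!}\,\partial_y^\beta F_l(x,0).
\]
Then $\prod_{j}(m_j+1)=N^D$. By convention, $F_{D+1}=0$ and $L_{j_*+1}=0$.

The idea is to imitate a condition on $L_{j+1}F$ by $m_j+1$ conditions on $L_jF$, one of which is slightly twisted. For $\pp_j=y^\beta\ee_l$ and $\epsilon\in\R$, we define the twisting operator $S^j_\epsilon$ as follows.

\begin{description}
\item[Case 1:] $n\ge2$ and $|\beta|<m-1$. The next multiindex is $\beta+\uu_1$. Put
\[
S^j_\epsilon F(x,y)=F(x,y+\epsilon\uu_1).
\]
\item[Case 2:] $|\beta|=m-1$, and $\beta$ is not the last multiindex. Let $d=\beta_s$ be the first nonzero entry of $\beta$. Then $s<n-1$, and the next multiindex is $\beta+\Delta$, where $\Delta=\uu_{s+1}-d\uu_s$. Put
\[
S^j_\epsilon F(x,y)=F(x,y+\epsilon y_s^d\uu_{s+1}).
\]
\item[Case 3:] $\beta$ is the last multiindex. (This is always so if $n=1$ or $m=1$.) Put
\[
S^j_\epsilon F=F+\epsilon y^\beta F_{l+1}\ee_l.
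\]
\end{description}
In each case $S^j_\epsilon$ leaves the variable $x$ alone, and its inverse is $S^j_{-\epsilon}$.

\begin{lemma}\label{twist}
Fix $j\le j_*$. Let $0<r\le1$, and put
\[
\epsilon=r^{m_j-1}\omega(r)^{2/3},\qquad S=S^j_\epsilon.
\]
There is a number $c_j>0$, independent of $r$, for which the following hold.
\begin{itemize}
\item[\rm(a)] If $G$ is of class $C^{m-1,\omega}$, then
\[
L_jSG(0)=L_jG(0)+c_j\epsilon L_{j+1}G(0)+O(\epsilon\,\omega(\epsilon)).
\]
If $G$ is smooth, the error is $O(\epsilon^2)$.
\item[\rm(b)] Let $G$ be smooth. Suppose that for $|x|\le r$ and $a\le m$ we have $L_iG=0$ for all $i<j$, and $\partial_x^aL_jG=O(\epsilon r^{-a})$. Then, for the same $x$ and $a$,
\[
\partial_x^aL_iSG=O\big(r^{m_i-1-a}\omega(r)^{4/3}\big)\qquad(i<j).
\]
\end{itemize}
The implied constants depend only on $m,n,D$, on the constant in the hypothesis of {\rm(b)}, and on the norm of $G$ on the ball $\{|z|\le2\}$. This norm is taken in $C^{m-1,\omega}$, or in $C^{2m}$ for the statements about smooth $G$.
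\end{lemma}

\begin{proof}
Let $\pp_j=y^\beta\ee_l$. In (b), let $\pp_i=y^\gamma\ee_{l'}$. For any multiindex $\sigma$, write $G_\sigma(x)=\partial_y^\sigma G_{l'}(x,0)/\sigma!$.

\smallskip\noindent\underline{Case 1.}
Part (a) is Taylor's theorem, with $c_j=\beta_1+1$. For (b), note that $m_j\ge2$, so that $\epsilon\le r\omega(r)^{2/3}$. Taylor's theorem gives
\[
L_iSG=\sum_{h<m_i}\binom{\gamma_1+h}{h}\epsilon^hG_{\gamma+h\uu_1}+O(\epsilon^{m_i}),
\]
and this expansion may be differentiated $m$ times in $x$. The remainder is acceptable, because $\epsilon^{m_i}\le r^{m_i}\omega(r)^{2/3}\le r^{m_i-1}\omega(r)^{5/3}$.

All terms of the sum vanish unless $l'=l$ and $\beta=\gamma+h_0\uu_1$, where $h_0=m_i-m_j\ge1$. In that case the terms with $h<h_0$ vanish. The $a$-th derivative of each remaining term is $O(\epsilon^{h_0+1}r^{-a})$. This is acceptable, since
\[
\epsilon^{h_0+1}\le r^{m_j-1+h_0}\omega(r)^{4/3}=r^{m_i-1}\omega(r)^{4/3}.
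\]

\smallskip\noindent\underline{Case 2.}
Here $m_j=1$, so $\epsilon^2=\omega(r)^{4/3}$. We have the exact formula
\[
L_iSG=\sum_{0\le h\le\gamma_s/d}\binom{\gamma_{s+1}+h}{h}\epsilon^hG_{\gamma+h\Delta},
\]
and $|\gamma+h\Delta|\le|\gamma|$ in each term. The formula also holds for $i=j$, where it gives (a) with $c_j=\beta_{s+1}+1$ and no error.

In (b), a term can be nonzero only if $l'=l$ and $\gamma+h\Delta$ equals or follows $\beta$. This forces $h\ge1$. If $\gamma+h\Delta=\beta$, then $|\gamma|=m-1$, and the $a$-th derivative of the term is $O(\epsilon^2r^{-a})$.

Suppose instead that $\gamma+h\Delta$ follows $\beta$. Since $\gamma$ precedes $\beta$, the three multiindices agree in all positions beyond $s+1$. Also, $\beta$ is the last multiindex with its given entries in the positions beyond $s$. Hence $\gamma_{s+1}+h\ge\beta_{s+1}+1$. Together with $\gamma_s\ge hd$, this yields
\[
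|\gamma|\ge|\beta|+(h-1)(d-1).
\]
So again $|\gamma|=m-1$, and all these inequalities are equalities. If $h=1$, they would give $\gamma=\beta$. Thus $h\ge2$, and the term and its derivatives are $O(\epsilon^2)$.

In both situations $m_i=1$, so (b) follows.

\smallskip\noindent\underline{Case 3.}
Here $L_jSG=L_jG+\epsilon L_{j+1}G$, and $L_iSG=L_iG$ for $i<j$. Both assertions follow, with $c_j=1$.
\end{proof}

A \underline{frame} is a finite composition $\Psi$ of operators $S^j_\epsilon$ and translations $\tau_hF(x,y)=F(x+h,y)$. Every frame has the form $\Psi F=\Theta\cdot(F\circ\psi)$, where $\psi$ is a diffeomorphism of $\R^n$ and $\Theta$ is a smooth invertible matrix function. We call $\psi(0)$ the \underline{site} of $\Psi$.

\begin{definition}
Let $1\le j\le j_*+1$. A \underline{$j$-system} is a finite family of pairs $(\Psi,b)$, where the $\Psi$ are frames with distinct sites and $b\in\R$. A function $F$ \underline{solves} the system if, for every pair,
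\begin{align}
\partial_x^aL_i\Psi F(0)&=0\qquad(i<j,\ a<m_i),\label{E1}\\
L_j\Psi F(0)&=b.\label{E2}
\end{align}
Given $\eta>0$, we call the system \underline{$\eta$-critical} if the following hold.
\begin{itemize}
\item[(C1)] No $F$ with $\|F\|\le1$ solves the system.
\item[(C2)] If any one pair is marked, then there is an $F\in C_0^\infty(\R^n,\R^D)$ with $\|F\|<\eta$ and with two further properties. For every pair, $L_i\Psi F$ vanishes near $0$ for all $i<j$. For every unmarked pair, \eqref{E2} holds.
\end{itemize}
\end{definition}

\begin{lemma}\label{descend}
Let $j\le j_*$. If there is an $\eta$-critical $(j+1)$-system with $k$ pairs, then there is an $\eta$-critical $j$-system with $(m_j+1)k$ pairs.
\end{lemma}

\begin{proof}
Let $r>0$ be small, and let $\epsilon$ and $S$ be as in Lemma \ref{twist}. Replace each pair $(\Psi,b)$ of the given system by the $m_j+1$ pairs
\begin{equation}\label{newpairs}
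(S\Psi,\ c_j\epsilon b),\qquad(\tau_r\Psi,0),\ (\tau_{2r}\Psi,0),\ \dots,\ (\tau_{m_jr}\Psi,0).
\end{equation}
For small $r$, the new sites are distinct. We show that the new system is $\eta$-critical once $r$ is small enough. Implied constants may depend on the given system and on the functions furnished by its property (C2), but not on $r$.

\smallskip\noindent\underline{Proof of (C1).}
Suppose that, along a sequence $r\to0$, the new system has solutions $F_r$ with $\|F_r\|\le1$. By the Arzel\`a--Ascoli theorem, we may assume that $F_r\to F$ locally in $C^{m-1}$, with $\|F\|\le1$. Fix an old pair $(\Psi,b)$. The functions $G_r=\Psi F_r$ are bounded in $C^{m-1,\omega}$ on each ball, and they converge locally in $C^{m-1}$ to $G=\Psi F$.

For $i<j$ and $a<m_i$, we have $\partial_x^aL_iG_r(r)=0$. Hence $\partial_x^aL_iG(0)=0$. Next, $L_jG_r$ vanishes at $r,2r,\dots,m_jr$, so Rolle's theorem gives
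\[
\partial_x^aL_jG_r(0)=O\big(r^{m_j-1-a}\omega(r)\big)\qquad(a<m_j).
\]
Thus $\partial_x^aL_jG(0)=0$ for $a<m_j$. Finally, by Lemma \ref{twist}(a),
\[
c_j\epsilon b=L_jSG_r(0)=O\big(r^{m_j-1}\omega(r)\big)+c_j\epsilon L_{j+1}G_r(0)+O(\epsilon\,\omega(\epsilon)).
\]
Divide by $\epsilon$ and let $r\to0$, to find that $L_{j+1}G(0)=b$. So $F$ solves the old system, which is impossible.

\smallskip\noindent\underline{Proof of (C2).}
Mark a new pair, and mark the old pair from which it came. Let $F$ be the function given by (C2) for the old system. We correct $F$ separately near each old site.

Fix an old pair $(\Psi,b)$, and put $b'=L_{j+1}\Psi F(0)$. Thus $b'=b$ unless this pair is marked. If the marked new pair is $(\tau_{h_0r}\Psi,0)$, let $p$ be the polynomial in $x$ of degree less than $m_j$ with
\[
p(0)=c_j\epsilon(b-b'),\qquad p(hr)=0\quad(1\le h\le m_j,\ h\ne h_0).
\]
Otherwise let $p=0$. The coefficients of $p$ are $O(\epsilon r^{1-m_j})=O(\omega(r)^{2/3})$, and $\partial_x^ap=O(\epsilon r^{-a})$ for $|x|\le r$. Put
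\[
H=\chi(\,\cdot/r_0)\,p(x)\,\pp_j,\qquad G=\Psi F+H,
\]
where $r_0$ is a small fixed number, chosen so that $\Psi^{-1}H$ vanishes near the other old sites. On a fixed interval about $0$, we have $L_iG=0$ for $i<j$, and $L_jG=p$. Also $L_{j+1}G(0)=b'$. Hence $G$ satisfies what (C2) requires at the last $m_j$ pairs in \eqref{newpairs}.

It remains to treat the first pair. For $i<j$, put $\delta_i(x)=L_iSG(x)$. If the first pair is marked, put $\delta_j=0$. Otherwise, let $\delta_j$ be the constant $L_jSG(0)-c_j\epsilon b$. In that case $p(0)=c_j\epsilon(b-b')$, so $\delta_j=O(\epsilon^2)$ by Lemma \ref{twist}(a). Together with Lemma \ref{twist}(b), this gives
\[
\partial_x^a\delta_i=O\big(r^{m_i-1-a}\omega(r)^{4/3}\big)\qquad(i\le j,\ a\le m,\ |x|\le r).
\]
Consequently, the function
\[
H'=\chi(\,\cdot/r)\sum_{i\le j}\delta_i(x)\,\pp_i
\]
satisfies $\partial^\alpha H'=O(r^{m-1-|\alpha|}\omega(r)^{4/3})$ for $|\alpha|\le m$. So does $\Psi^{-1}S^{-1}H'$.

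Now add $\Psi^{-1}(H-S^{-1}H')$ to $F$. By \eqref{bump}, the added function has norm $O(\omega(r)^{1/3})$. In the frame $S\Psi$, the corrected function is $SG-H'$, which satisfies what (C2) requires at the first pair. The other pairs in \eqref{newpairs} are unaffected, because $S^{-1}H'$ is supported in $\{|x|\le r/2\}$.

After doing this at every old site, we have a function as in (C2), provided $r$ is small. There are only finitely many ways to mark a pair, so one value of $r$ serves for all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T6}]
Let $\eta=1/M$. The $(j_*+1)$-system consisting of the single pair $(\mathrm{id},1)$ is $\eta$-critical. Indeed, it has no solution because $L_{j_*+1}=0$, and the function $F=0$ satisfies (C2).

Apply Lemma \ref{descend} for $j=j_*,\dots,1$. We obtain an $\eta$-critical $1$-system with $\prod_j(m_j+1)=N^D$ pairs. Let $E$ be its set of sites. For $j=1$, condition \eqref{E1} is empty. Condition \eqref{E2} says that the first component of $\Theta(0)F(\psi(0))$ equals $b$, that is, that $F(\psi(0))$ lies in a given affine hyperplane. Dilating these hyperplanes by the factor $M$ gives the required sets $K(z)$.
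\end{proof}

\section{The Sharp Finiteness Principles}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $k_0$ be the finiteness constant supplied by Theorem \ref{T1}. In either flavor, suppose that every subset of $E$ with at most $N^D$ points has a selection of norm at most $1$. Apply Theorem \ref{T5} for $k=N^D+1,\dots,k_0$ in turn, dilating the sets $K(z)$ at each step. We find that every subset with at most $k_0$ points has a selection of norm at most $C(m,n,D)$. After one more dilation, Theorem \ref{T1} gives the required selection on $E$. Theorem \ref{T6} shows that $N^D$ cannot be lowered.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fefferman \cite{F05b} proved the first assertion with some number $k_0(m,n)$ in place of $N(m,n)$, and with a constant independent of $\omega$; see also \cite[Theorem 1.1]{S08}. We lower $k_0$ to $N$ as above, using Theorem \ref{T5} with $D=1$ and $K(z)=\{f(z)\}$. The second assertion is Theorem \ref{T6} with $D=1$, since a hyperplane in $\R$ is a point.
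\end{proof}

\section{Interpolation by Nonnegative Functions}

\begin{proof}[Proof of Theorem \ref{T4}]
As in \cite{FIL}, flavor (B) follows from the selection theorem. We apply Theorem \ref{T2} on all of $\R^n$, with $K(z)=\{f(z)\}$ for $z\in E$ and $K(z)=[0,\infty)$ for $z\notin E$.

In flavor (A), the result just proved gives an extension $F\ge0$ of $C^{m-1,1}$ norm at most $C$. We must smooth it. Let $Z=\{z\in E:f(z)=0\}$. Put $\chi_z=\chi((\,\cdot-z)/r)$, where $r\le1$ is smaller than all distances between points of $E$.

If $m\le2$, then $J_zF=0$ for $z\in Z$. We multiply $F$ by $1-\sum_{z\in Z}\chi_z$, which increases its norm by at most a constant factor. If $m\ge3$, we add to $F$ a small positive multiple of $\sum_{z\in Z}|\cdot-z|^2\chi_z$. Now decrease $r$. We can arrange that, on the closed ball of radius $r$ about each $z\in E$, the modified function $F$ is
\begin{itemize}
\item strictly positive, if $z\notin Z$;
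\item identically zero, if $z\in Z$ and $m\le2$;
\item of class $C^2$ with positive definite Hessian, if $z\in Z$ and $m\ge3$.
\end{itemize}
Let $F_\theta$ be the convolution of $F$ with a nonnegative mollifier of width $\theta$. Then $F_\theta\ge0$ and $\|F_\theta\|_{C^m}\le C$, and $F_\theta\to F$ in the $C^{m-1}$ norm as $\theta\to0$. With the new value of $r$, put
\[
\tilde F=F_\theta-\sum_{z\in E}\chi_z\,J_z(F_\theta-F).
\]
The sum tends to zero in $C^m$, and $J_z\tilde F=J_zF$ for $z\in E$. Away from the balls of radius $r/2$ about the points of $E$, we have $\tilde F=F_\theta\ge0$. On each of these balls, for small $\theta$, the function $\tilde F$ is either positive, or zero, or convex with vanishing value and gradient at the center. So $\tilde F$ is the required extension.

To see that $N$ cannot be lowered in either flavor, take the example of Theorem \ref{T6} with $D=1$ and $K(z)=\{f_0(z)\}$. Then $|f_0|\le1$ on $E$. Put $f=1+f_0$. On each proper subset of $E$, the function $f$ agrees with a nonnegative function of norm at most $2$. But every extension of $f$ from $E$ has norm greater than $M-1$, and $M$ is arbitrary.
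\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} E. Bierstone and P. Milman, $C^m$-norms on finite sets and $C^m$ extension criteria, \emph{Duke Math. J.} 137 (2007), 1--18.

\bibitem{BS94} Yu. Brudnyi and P. Shvartsman, Generalizations of Whitney's extension theorem, \emph{Internat. Math. Res. Notices} (1994), no.~3, 129--139.

\bibitem{BS01} Yu. Brudnyi and P. Shvartsman, Whitney's extension problem for multivariate $C^{1,\omega}$-functions, \emph{Trans. Amer. Math. Soc.} 353 (2001), 2487--2512.

\bibitem{Br} P. Brunovsk\'y, A classification of linear controllable systems, \emph{Kybernetika} 6 (1970), 173--188.

\bibitem{CFI} J. Carruth, A. Frei-Pearson and A. Israel, The norm of linear extension operators for $C^{m-1,1}(\R^n)$, arXiv:2109.03770.

\bibitem{F05} C. Fefferman, A sharp form of Whitney's extension theorem, \emph{Ann. of Math.} 161 (2005), 509--577.

\bibitem{F05b} C. Fefferman, A generalized sharp Whitney theorem for jets, \emph{Rev. Mat. Iberoamericana} 21 (2005), 577--688.

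\bibitem{FIL} C. Fefferman, A. Israel and G. K. Luli, Finiteness principles for smooth selection, arXiv:1511.04804; see also \emph{Geom. Funct. Anal.} 26 (2016), 422--477. Theorem numbers refer to the arXiv version.

\bibitem{FK} C. Fefferman and B. Klartag, An example related to Whitney extension with almost minimal $C^m$ norm, \emph{Rev. Mat. Iberoamericana} 25 (2009), 423--446.

\bibitem{FS} C. Fefferman and P. Shvartsman, Sharp finiteness principles for Lipschitz selections, \emph{Geom. Funct. Anal.} 28 (2018), 1641--1705.

\bibitem{G} G. Glaeser, \'Etude de quelques alg\`ebres tayloriennes, \emph{J. Analyse Math.} 6 (1958), 1--124.

\bibitem{JLO} F. Jiang, G. K. Luli and K. O'Neill, On the shape fields finiteness principle, arXiv:2010.09827.

\bibitem{Ro} H. H. Rosenbrock, \emph{State-Space and Multivariable Theory}, Nelson, London, 1970.

\bibitem{S87} P. Shvartsman, On the traces of functions of the Zygmund class, \emph{Siberian Math. J.} 28 (1987), 853--863.

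\bibitem{S08} P. Shvartsman, The Whitney extension problem and Lipschitz selections of set-valued mappings in jet-spaces, \emph{Trans. Amer. Math. Soc.} 360 (2008), 5529--5550.

\bibitem{S18} P. Shvartsman, Sobolev functions on closed subsets of the real line: long version, arXiv:1808.01467.

\bibitem{W1} H. Whitney, Analytic extensions of differentiable functions defined in closed sets, \emph{Trans. Amer. Math. Soc.} 36 (1934), 63--89.

\bibitem{W2} H. Whitney, Differentiable functions defined in closed sets. I, \emph{Trans. Amer. Math. Soc.} 36 (1934), 369--387.

\end{thebibliography}

\end{document}
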